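\documentclass[11pt]{article}
\usepackage[letterpaper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\sM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}

\title{Dimension drop for the exit measure of random walks driven by the two-dimensional Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

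\begin{document}
\maketitle

\begin{abstract}
Consider the random walk on a fine planar lattice whose edge resistances are $e^{\gamma\phi}$, where $\phi$ is a regularized Gaussian free field. Ding and Wang conjectured that, in the scaling limit, its exit measure from the unit ball is carried by a set of dimension less than $1$. We prove this for every $\gamma>0$, and we show that for the square the dimension is $1-\gamma^2/4+o(\gamma^2)$ as $\gamma\to0$. Moreover, for every $\gamma>0$ there is a single random set which carries the limiting exit measures of all simply connected domains and meets every $C^1$ curve in dimension at most $1-c(\gamma)$.
\end{abstract}

\section{Introduction}
In this paper we ask where a random walk driven by the planar Gaussian free field (GFF) leaves a domain. We use the model of Ding and Wang \cite{DW}. Let $W$ be a white noise on $\R^2\times(0,\infty)$. For integers $l<n$, set
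\begin{equation}\label{field}
\phi_{l,n}(x)=\int_{4^{-n}}^{4^{-l}}\int_{\R^2}k_t(x-y)\,W(dy,dt),\qquad k_t(x)=\frac{1}{\sqrt\pi\,t}e^{-|x|^2/t}.
\end{equation}
Then $\phi_n=\phi_{0,n}$ is the white noise approximation of the GFF at scale $2^{-n}$, normalized to have variance $n\log2$. Let $\Z_n^2=2^{-n}\zeta_n^{-1}\Z^2$, where $\zeta_n\ge\sqrt n$ is an integer. For $\gamma>0$, give each edge $e$, with midpoint $m_e$, the conductance $\sigma_e=\exp(-\gamma\phi_n(m_e))$. The walk chooses its steps with probabilities proportional to the conductances. We write $B(z,r)=z+[-r,r]^2$ and $B(r)=B(0,r)$, and $\dim$ denotes Hausdorff dimension.

For $\gamma$ below a small constant $\gamma_0$, it is proved in \cite{DW} that these walks have subsequential scaling limits. The authors conjecture \cite[Remark 1.7]{DW} that the limits are very different from a time-changed Brownian motion, and specifically that the exit measure from the unit ball lives on a set of dimension less than $1$. Our first result proves this at every temperature.

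If $D$ is a finite set of vertices and $v\in D$, let $\omega_n^{v,D}$ be the quenched law of the first vertex outside $D$ visited by the walk from $v$. For a bounded domain $D\subset\R^2$ containing $0$, let $D_n$ be the complement in $\Z_n^2$ of the infinite component of $\Z_n^2\setminus D$. If $D$ is convex, this is just $D\cap\Z_n^2$. A \emph{limiting exit measure} of $D$ is a subsequential limit in law of the random probability measures $\omega_n^{0,D_n}$. Such limits exist by compactness.

\begin{thm}\label{thm1}
For every $\gamma>0$ there exists $c=c(\gamma)>0$ such that every limiting exit measure of a bounded domain $D$ is almost surely carried by a set of dimension at most $\dim\partial D-c$. In particular, for a square or a disc it is carried by a set of dimension at most $1-c$.
\end{thm}

We deduce this from a stronger statement, in which one set serves all domains and all starting points. The domains may even be chosen after seeing the environment.

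\begin{thm}\label{thm2}
For every $\gamma>0$ there exists $c=c(\gamma)\in(0,1)$ with the following property. Every sequence of integers $n\to\infty$ has a subsequence along which the networks can be coupled with each other, and with a random Borel set $\cS\subset\R^2$, so that the following hold.
\begin{enumerate}
\item[(i)] Almost surely, $\cS$ carries all exit measures in the following sense. Suppose that, along some further subsequence, $D_n\subset\Z_n^2$ are uniformly bounded sets with connected complements, $v_n\in D_n$ converge to $v$, and $\omega_n^{v_n,D_n}\to\omega$ weakly. Then $\omega(\cS\cup\{v\})=1$.
\item[(ii)] Almost surely, $\dim(\cS\cap\Gamma)\le1-c$ for every regular $C^1$ curve $\Gamma$, and $\cS$ meets every rectifiable curve in a set of zero length.
\item[(iii)] For every deterministic $E\subset\R^2$, almost surely $\dim(\cS\cap E)\le\max\{\dim E-c,0\}$.
\end{enumerate}
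\end{thm}

At high temperature, where the conjecture was made, we determine the drop to leading order.

\begin{thm}\label{thm3}
For every $\epsilon>0$ there exists $\gamma_\epsilon>0$ such that the following holds for $0<\gamma<\gamma_\epsilon$. Every limiting exit measure of the square $(-1,1)^2$ is almost surely carried by a set of dimension at most $1-(\frac14-\epsilon)\gamma^2$, and almost surely vanishes on all Borel sets of dimension less than $1-(\frac14+\epsilon)\gamma^2$.
\end{thm}

\begin{rmk}
The endpoint of a curve is a continuous function of the curve. Hence, for $\gamma<\gamma_0$, Theorem \ref{thm1} applies to the exit point of each scaling limit in \cite[Theorem 1.2]{DW}. A time change does not affect exit points, so none of these limits is a time change of Brownian motion.
\end{rmk}

\begin{rmk}
The constant $1/4$ has a simple heuristic explanation. To first order in $\gamma$, the logarithm of the exit density is a log-correlated Gaussian field on the boundary, with variance $\frac12\gamma^2\log(1/r)$ at scale $r$. The multiplicative chaos \cite{Kah} of such a field has dimension $1-\gamma^2/4$. The chaos built from the conductances along the boundary has the different dimension $1-\gamma^2/2$.
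\end{rmk}

\begin{rmk}
We give no lower bound on the dimension for large $\gamma$, and we do not show that the exit measure is exact dimensional.
\end{rmk}

\subsection{Background and related work}
Biskup, Ding and Goswami \cite{BDG} studied the walk driven by the discrete GFF. They proved recurrence and found the exponents of the return probability and of the expected exit time. Ding and Wang \cite{DW} proved tightness of the resistances and of the walks for small $\gamma$. Recently, Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved that a Brownian particle in a weak log-correlated potential has a unique scaling limit in every dimension $d\ge2$, and that the law of the limit is singular with respect to Brownian motion. That singularity is deduced from the anomalous scaling of exit times. It does not by itself separate the limit from a time-changed Brownian motion such as Liouville Brownian motion \cite{GRV,Ber}. Our results concern the trace of the walk, and the first two do not require weak disorder. In the hydrology literature, Veneziano and Essiam \cite{VE} argued non-rigorously that the flow in the bulk of such a medium is multifractal.

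For Brownian motion, the exit measure of a Jordan domain with rectifiable boundary is equivalent to arc length, by the theorem of F.\ and M.\ Riesz. By Makarov's theorem \cite{Mak}, it has dimension $1$ for every simply connected domain. Theorem \ref{thm2} shows that both statements fail as soon as $\gamma>0$. Elliptic operators with singular exit measures were constructed in \cite{CFK,MM}, using coefficients designed for one given boundary. Here the medium is stationary, and every rectifiable boundary is affected. A dimension drop caused by a random environment is also known on Galton--Watson trees \cite{LPP}.

We borrow several ideas. The principle that a definite non-uniformity at most scales forces a dimension drop goes back at least to Bourgain \cite{Bou}. Our Russo--Seymour--Welsh (RSW) estimate follows the conformal argument of Dub\'edat and Falconet \cite{DF}, which was adapted to resistances in \cite{DW}. The decay of energy across scales in Section \ref{sec6} is close to \cite[Section 6]{DW}. Bounding fluctuations through the sensitivity to the conductances is a standard method in stochastic homogenization \cite{GO}. Section \ref{sec5} contains network versions of classical boundary estimates \cite{CFMS}.

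\subsection{Outline}
\subsubsection{All temperatures}
The proof of Theorem \ref{thm2} uses neither tightness of resistances nor a Harnack inequality. It rests on a local configuration which we call a \emph{shield}: a highly conducting annulus between two highly resistive ones.

In \textbf{Section \ref{sec2}}, we show that the core of a shield receives only a small fraction of the exit measure of the whole shield, whatever the domain and the rest of the network may be. In \textbf{Section \ref{sec3}}, we show that shields appear with positive probability at every scale, and we prove a decoupling lemma. In \textbf{Section \ref{sec4}}, we build from the shields a product of weights over scales. Its integral against any exit measure stays bounded, while it grows exponentially at most points of any smooth curve. The set $\cS$ consists of the points where it grows slowly.

\subsubsection{High temperature}
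Given a boundary interval, consider the difference of the exit measures of its two halves, divided by their sum. We call this the \emph{imbalance}. The main task is to show that its variance is $\frac12\gamma^2\log2+o(\gamma^2)$, uniformly in $n$. A direct expansion in $\gamma$ is not available, since $\gamma\phi_n$ is unbounded as $n\to\infty$. We use instead two facts. The imbalance has mean zero by symmetry, and its gradient with respect to the noise is exactly $\gamma$ times a smoothing of a mutual energy measure. It is therefore enough to identify that measure up to an error $o(1)$.

In \textbf{Section \ref{sec5}}, we prove deterministic boundary estimates. In \textbf{Section \ref{sec6}}, we compute the variance. In \textbf{Section \ref{sec7}}, we combine the scales and prove Theorem \ref{thm3}.

\subsection*{Convention on constants}
The letters $C,c$ denote positive constants which may change from line to line. They never depend on $n$ or $\zeta_n$. In Sections \ref{sec32}, \ref{sec33} and \ref{sec4} they may depend on $\gamma$, and elsewhere they do not. We write $x\asymp y$ if $cy\le x\le Cy$. A radius is \emph{dyadic} if it is an integer power of $2$.

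\section{Preliminaries on electric networks}\label{sec2}
In this section, $\sigma_e>0$ are arbitrary conductances on $a\Z^2$. For an edge $e=(x,y)$, write $\nabla f(e)=f(y)-f(x)$ and $\bar f(e)=\frac12(f(x)+f(y))$, so that $\nabla(fg)=\bar f\,\nabla g+\bar g\,\nabla f$. The mutual energy measure of $f$ and $g$ is
\[
\mu_{f,g}=\sum_e\sigma_e\nabla f(e)\nabla g(e)\,\delta_{m_e},
\]
where each edge is counted once. Its total mass is $\cE(f,g)$. We abbreviate $\mu_f=\mu_{f,f}$ and $\cE(f)=\cE(f,f)$. Let $Lf(x)=\sum_{y\sim x}\sigma_{xy}(f(y)-f(x))$, and call $f$ harmonic where $Lf=0$. If $f$ or $g$ has finite support, then $\sum fLg=-\cE(f,g)$. The Green function $G_v$ of a finite set $D$ vanishes off $D$ and satisfies $LG_v=\omega^{v,D}-\delta_v$. It is symmetric: $G_v(x)=G_x(v)$.

\subsection{Energy and oscillation}
Let $r\ge100a$ and $A(z,r)=B(z,2r)\setminus B(z,r)$. A \emph{crossing} of $A(z,r)$ is a lattice path from $B(z,r)$ to the complement of $B(z,2r)$. Define the conductance across this annulus by
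\[
\sC(z,r)=\min\{\cE(\eta):\ \eta=1\text{ on }B(z,1.2r),\ \eta=0\text{ off }B(z,1.8r)\}.
\]
Define the resistance around it, $\sR(z,r)$, by the same formula on the dual lattice with conductances $1/\sigma_e$. The minimizers take values in $[0,1]$. Both quantities depend only on the edges in $A(z,r)$. Note that if $\log\sigma$ is changed by a function of oscillation $x$, then a product $\sC\,\sR$ changes by a factor at most $e^x$.

\begin{defi}
A function $u$ is \emph{tame} in a box $B$ if there is a set $Z$ of vertices, possibly empty, such that $u$ is constant on $Z$, $u$ is harmonic on $B\setminus Z$, and every vertex of $Z$ is joined within $Z$ to a vertex outside $B$.
\end{defi}

The typical example is a harmonic function near a piece of the boundary on which it is constant. We always extend it by that constant across the boundary.

\begin{lem}\label{basic}
Write $\sC=\sC(z,r)$, $\sR=\sR(z,r)$ and $A=A(z,r)$.
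\begin{enumerate}
\item[(a)] If $f\ge b$ on one crossing of $A$ and $f\le b'<b$ on another, then $(b-b')^2\le\sR\,\mu_f(A)$.
\item[(b)] If $u$ is tame in $B(z,2r)$, then
\[
\mu_u(B(z,r))\le4\sC\,(\osc_{B(z,2r)}u)^2,\qquad(\osc_{B(z,r)}u)^2\le\sR\,\mu_u(A).
\]
\item[(c)] If moreover $u\ge0$ and $u=0$ on $Z$, then $\sum_{B(z,r)}Lu\le4\sC\max_{B(z,2r)}u$.
\item[(d)] If $u>0$ is harmonic in $B(z,4r)$, then $(\osc_{B(z,r)}\log u)^2\le\sR\,\sC(z,2r)$.
\item[(e)] If the complement of $D$ contains a crossing of $A$ and $v\notin B(z,2r)$, then $G_v\le\sR$ on $B(z,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\eta^*$ be the dual minimizer, viewed as a function on faces, and let $s$ be uniform on $(0,1)$. The boundary of $\{\eta^*>s\}$ contains a circuit in $A$ surrounding $B(z,r)$. An edge $e$ lies on this circuit with probability at most $|\nabla\eta^*(e^*)|$. The circuit meets both crossings. Hence $b-b'\le\sum_e|\nabla\eta^*(e^*)||\nabla f(e)|$, and we apply Cauchy--Schwarz.

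(b) Let $\eta$ be the minimizer for $\sC$. Let $b$ be the value of $u$ on $Z$, or any value of $u$ in $B(z,2r)$ if $Z$ misses this box. Put $M=\max_{B(z,2r)}|u-b|$ and $X=\sum\sigma_e\overline{\eta^2}|\nabla u|^2$. We have $\cE(\eta^2(u-b),u)=0$ and $\bar\eta^2\le\overline{\eta^2}$. Thus $X\le2M\sqrt{\sC X}$, that is, $X\le4\sC M^2$. This gives the first bound. By the maximum principle, each $x\in B(z,r)$ starts a crossing on which $u\ge u(x)$, and one on which $u\le u(x)$. So the second bound follows from (a).

(c) Take $b=0$ above. Since $Lu\ge0$, the sum is at most $\sum\eta^2Lu=-\cE(\eta^2,u)\le2\sqrt{\sC X}\le4\sC M$.

(d) Let $\eta$ be the minimizer for $\sC(z,2r)$, and put $s_e=\sqrt{u(y)/u(x)}$ for $e=(x,y)$. The identity $\cE(\eta^2/u,u)=0$ can be rewritten as $\sum_e\sigma_e(\eta(x)s_e-\eta(y)/s_e)^2=\cE(\eta)$. Since $|s-1/s|\ge|\log s^2|$, we get $\mu_{\log u}(A)\le\sC(z,2r)$. Now apply (a) as in (b).

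(e) Let $x\in B(z,r)$ and $t=G_v(x)>0$. The set $\{G_v\ge t\}$ connects $x$ to $v$, and $\cE(G_v\wedge t)\le\cE(G_v\wedge t,G_v)=t$. By (a), $t^2\le\sR t$.
\end{proof}

The two bounds in (b) give $\mu_u(B(z,r))\le4\sC(z,r)\sR(z,2r)\mu_u(A(z,2r))$ for $u$ tame in $B(z,4r)$. For such $u$, therefore,
\begin{equation}\label{hole}
\sC(z,r)\sR(z,2r)\le\Lambda\quad\Longrightarrow\quad\mu_u(B(z,r))\le\frac{4\Lambda}{4\Lambda+1}\,\mu_u(B(z,4r)).
\end{equation}

\subsection{Shields}
\begin{defi}
The pair $(z,r)$ is a \emph{$\delta$-shield} if $\sR(z,4r)\max\{\sC(z,r),\sC(z,16r)\}\le\delta$.
\end{defi}

\begin{prop}\label{shield}
Let $(z,r)$ be a $\delta$-shield with $\delta\le1/8$. If $D$ is finite with connected complement and $v\in D\setminus B(z,32r)$, then $\omega=\omega^{v,D}$ satisfies
\[
\omega(B(z,r))\le16\,\delta\,\omega(B(z,32r)).
\]
\end{prop}

\begin{proof}
We may assume $\omega(B(z,r))>0$. The function $G_v$ is tame in $B(z,32r)$, with $Z$ the complement of $D$. Let $M=\max_{B(z,2r)}G_v>0$. By Lemma \ref{basic}(c),
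\begin{equation}\label{sh1}
\omega(B(z,r))\le4M\sC(z,r).
\end{equation}
Let $g=G_v\wedge M$, let $\eta$ be the minimizer for $\sC(z,16r)$, and put $X=\sum\sigma_e\overline{\eta^2}|\nabla g|^2$. The annulus $A(z,4r)$ has a crossing on which $g=M$, by the maximum principle. It also has a crossing in the complement of $D$, on which $g=0$. Hence $X\ge M^2/\sR(z,4r)$.

On $B(z,32r)$ we have $Lg\le\omega$: indeed $Lg\le LG_v$ where $G_v\le M$, and $Lg\le0$ elsewhere. Therefore
\[
M\omega(B(z,32r))\ge-\cE(\eta^2(M-g),g)\ge X-2M\sqrt{X\sC(z,16r)}\ge\frac X2-2M^2\sC(z,16r).
\]
Since $\delta\le1/8$, the right-hand side is at least $M^2/(4\sR(z,4r))$. Combine this with \eqref{sh1}.
\end{proof}

\section{Approximate independence and Russo--Seymour--Welsh estimates}\label{sec3}
Dilation by $2^j$ maps the network with field $\phi_{l,n}$ and mesh $2^{-n}\zeta^{-1}$, in law, to the one with field $\phi_{l-j,n-j}$ and mesh $2^{j-n}\zeta^{-1}$. Also, $-\phi_{l,n}$ has the law of $\phi_{l,n}$, so the dual network has the law of a translate of the original one.

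We use the following standard fact repeatedly. If the derivatives of order at most $3$ of a smooth centered Gaussian field have bounded variance on a unit box, then the field and its gradient have suprema with Gaussian tails. This follows from Sobolev's inequality and the Borell--TIS inequality. For example, for $l<k'\le k$, the oscillation of $\phi_{l,k'}$ on a box of side $C2^{-k}$ has Gaussian tails, uniformly in $l,k',k$.

\subsection{Local fields}
Let $T(z,\rho)=B(z,\rho)\times(0,\rho^2)$, and fix $K\ge2$. A \emph{block} consists of the sets
\[
V=B(z,r)\setminus B(z,s),\qquad T=T(z,Kr)\setminus T(z,s/K),\qquad0\le s<r,
\]
where nothing is removed if $s=0$. For $\phi=\phi_{l,n}$, the \emph{local field} $\phi^T$ is obtained by restricting the integral \eqref{field} to $T$. The \emph{remainder} of the block is $Y=\osc_V(\phi-\phi^T)$.

\begin{lem}\label{dec}
We have $\EE Y\le C/K$. Moreover, the following hold for any $k$ blocks, with absolute constants.
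\begin{enumerate}
\item[(a)] If the blocks are concentric and the sets $T_i$ are disjoint, then for $x\ge C/K$,
\[
\PP(Y_i>x\text{ for all }i)\le\exp(-cK^2x^2k).
\]
\item[(b)] If $s_i=0$ and $\sum_{j:r_j\le r_i}r_ir_j/(r_i^2+|z_i-z_j|^2)\le A$ for every $i$, then for $x>0$,
\[
\PP\Big(\sum_iY_i\ge Ck/K+x\Big)\le\exp(-cx^2/(Ak)).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The noise outside $T(z,Kr)$ generates a field whose derivatives of order $j\ge1$ have variance at most $C_j(Kr)^{-2j}$ on $B(z,Kr/2)$. So its expected oscillation on $B(z,r)$ is at most $C/K$. The noise in $T(z,s/K)$ generates a field whose derivatives of order $j\ge0$ have variance at most $C_jd^{-2j}e^{-c(Kd/s)^2}$ on $A(z,d)$, for $d\ge s$. Summing over $d=s,2s,4s,\dots$ gives $\EE Y\le C/K$.

Let $g_{z,\rho}(y,t)=\rho\,t^{-3/2}\exp(-c(\rho^2+|y-z|^2)/t)$, with $c$ small. For $(y,t)\notin T$,
\[
\osc_{x\in V}k_t(x-y)\le\frac CK\big(g_{z,Kr}+g_{z,s/K}\big)(y,t).
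\]
Outside $T(z,Kr)$ this follows from $|\nabla k_t(x)|\le Ct^{-3/2}e^{-|x|^2/2t}$. Inside $T(z,s/K)$ it follows from $k_t(x-y)\le t^{-1}e^{-s^2/4t}$. Hence $\sum_iY_i$ is a Lipschitz function of the noise, with constant $CK^{-1}\|\sum_i(g_{z_i,Kr_i}+g_{z_i,s_i/K})\|_2$. Integrating in $y$ and then in $t$ gives
\[
\langle g_{z,\rho},g_{z',\rho'}\rangle\le\frac{C\rho\rho'}{\rho^2+\rho'^2+|z-z'|^2}.
\]
In (a) the radii decrease geometrically, so the squared Lipschitz constant is at most $Ck/K^2$. In (b) it is at most $CAk$. Both claims now follow from Gaussian concentration.
\end{proof}

\subsection{Resistance around an annulus}\label{sec32}
For a random lattice path $\pi$, call $\sum_e\sigma_e^{-1}P(e\in\pi)^2$ its \emph{cost}. The effective resistance between two opposite sides of a rectangle is the least cost of a random path joining them. This follows by decomposing the unit current into paths.

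Let $Q_1,\dots,Q_4$ be the images of $[-1.7,1.7]\times[1.4,1.6]$ under rotations by right angles, and let $R_i$ be the effective resistance between the short sides of $Q_i$. Then
\begin{equation}\label{glue}
\sR(z,1)\le4(R_1+\dots+R_4)\quad\text{for all }z\in B(1/20).
\end{equation}
To see this, take optimal random paths $\pi_i$, and assign to each face the probability that their union separates it from infinity. This function is admissible for $\sR(z,1)$, and its gradient across $e$ is at most $\sum_iP(e\in\pi_i)$.

\begin{lem}\label{rsw}
For every $\gamma>0$, all large $n$ and all $z$, we have $\PP(\sR(z,1)\le C)\ge c$ and $\PP(\sC(z,1)\le C)\ge c$.
\end{lem}

\begin{proof}
We include the argument in order to cover all $\gamma$. It uses two facts about the field alone. First, the maximal oscillation of $\phi_n$ over one mesh size, within a bounded set, is tight \cite[Corollary 3.3]{DW}. Second, let $F$ be a conformal map between bounded convex domains, with $|F'|\ge1$ and $F',F''$ bounded. By \cite[Lemma 6]{DDDF} (see also \cite[Proposition 4.3]{DW}), there is a copy $\tilde\phi_n$ of $\phi_n$ such that, on any given compact subset of the domain,
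\begin{equation}\label{conf}
\tilde\phi_n\circ F=\phi_n+\phi^L+\phi^H.
\end{equation}
Here $\sup|\phi^L|$ is tight, and $\phi^H$ is a centered Gaussian field of bounded pointwise variance which is independent of $(\phi_n,\phi^L)$.

Take a self-dual lattice rectangle within one mesh size of $B(1)$. By duality \cite[Lemma 2.7]{DW}, with probability at least $1/2$ it has a random left-right path of cost at most $1$. Any such path touches its smallest enclosing circle at two points at distance at least $3/2$. Fix $\epsilon$ with $\log(1/(10\epsilon))=65$. By discretizing the circle and the two points, we find finitely many triples $(O,w_1,w_2)$ with the following properties. The set $O$ is an open disc of radius at most $2$, the points $w_1,w_2$ lie outside $\overline O$ and within $10\epsilon$ of it, and $|w_1-w_2|\ge5/4$. Every left-right path has, for one of the triples, a subpath which joins the $10\epsilon$-neighborhoods of $w_1$ and $w_2$ and stays in $O$ at distance at least $\epsilon$ from $\partial O$. Condition the random path on its most likely triple. We conclude that for one deterministic triple, with probability at least $c$, there is a random subpath $\pi$ of this kind with cost at most $C$.

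Let $F(x)=64\log\frac{x-w_1}{x-w_2}$ on $O$. Then $|F'|\ge1$. The domain $F(O)/64$ is the logarithm of a disc whose closure omits $0$, so it is bounded and convex, and its height is less than $\pi$. After a translation, $F(\pi)$ therefore crosses $[-2^{12},2^{12}]\times[-101,101]$ lengthwise. Let $\tilde\pi$ be a lattice path following $F(\pi)$ within two mesh sizes. If $\tilde\pi$ uses an edge $\tilde e$, then $\pi$ uses one of the boundedly many edges within $C$ mesh sizes of $F^{-1}(m_{\tilde e})$. Each edge arises in this way for boundedly many $\tilde e$. So by \eqref{conf}, the cost of $\tilde\pi$ for the field $\tilde\phi_n$ has conditional expectation, given $(\phi_n,\phi^L)$, at most a tight factor times the cost of $\pi$. By Markov's inequality, it is at most $C$ with probability at least $c$.

Apply this with $n-11$ in place of $n$ and the same $\zeta_n$, rescale by $2^{-11}$, and add the smooth field $\phi_{0,11}$. We obtain $\PP(R_i\le C)\ge c$. These four events are decreasing in the field, so they are positively associated \cite{Pitt}. Now \eqref{glue} and translation invariance give the bound for $\sR$. The bound for $\sC$ follows by duality.
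\end{proof}

\subsection{Probability of a shield}\label{sec33}
\begin{prop}\label{prob}
For all $\gamma,\delta>0$ there exist $p>0$ and $n_0$ such that, for all $z$ and $4\le k\le n-n_0$, the pair $(z,2^{-k})$ is a $\delta$-shield with probability at least $2p$.
\end{prop}

\begin{proof}
The field $\phi_{0,k-4}$ has tight oscillation on $B(z,2^{5-k})$ and is independent of $\phi_{k-4,n}$. So by scaling, and after decreasing $\delta$, we may take $k=4$. Let $A_1,A_2,A_3$ be the annuli $A(z,r)$ with $r=1/16,1/4,1$. By Lemma \ref{rsw} and scaling, each of $\sC(z,1/16)$, $\sR(z,1/4)$ and $\sC(z,1)$ is at most $C$ with probability at least $c$.

On $A_i$, replace $\phi_n$ by the part generated by the noise above the $1/100$-neighborhood of $A_i$. This changes the field on $A_i$ by a tight amount in supremum norm, and it makes the three quantities independent. Changing the field back, we see that all three are at most $C'$ simultaneously with probability at least $c'$.

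Choose a smooth compactly supported $g$ equal to $1$ near $A_1\cup A_3$ and to $-1$ near $A_2$. Let $F(y,t)=t_0^{-1}g(y)\one_{(t_0,2t_0)}(t)$, with $t_0$ a small constant. For large $n$, adding $sF$ to $W$ raises $\phi_n$ by at least $s$ on $A_1\cup A_3$, and lowers it by at least $s$ on $A_2$. This multiplies each of the three quantities by at most $e^{-\gamma s}$. Thus, for a large constant $s$, the noise $W+sF$ produces a $\delta$-shield with probability at least $c'$. By the Cameron--Martin formula and Cauchy--Schwarz, $W$ does so with probability at least $c'^2\exp(-s^2\|F\|_2^2)$.
\end{proof}

\section{A common carrier for the exit measures}\label{sec4}
In this section we prove Theorems \ref{thm1} and \ref{thm2}.

\subsection{Construction of the set}
Let $\delta=10^{-6}$, let $p$ be given by Proposition \ref{prob} for $\delta e^{-2\gamma}$-shields, and let $\theta=p/100$. We choose $K$ large, and then a power $N$ of $2$ which is large depending on $K$. Set
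\[
\ell_j=N^{-2j},\qquad r_j=\ell_j/N.
\]
Let $o$ be an independent uniform point of $[0,1)^2$. For $j\ge1$, the \emph{sites} of level $j$ are the points of $o+r_j\Z^2$. To such a site $z$ we attach the block with $V=B(z,32r_j)$, and we denote its remainder by $Y_z$. Sites of different levels are regarded as distinct.

If $K$ is large and $n$ is large depending on $j$, then $(z,r_j)$ is a $\delta e^{-\gamma}$-shield for the local field with probability at least $p$. This follows from Proposition \ref{prob} and $\EE Y_z\le C/K$. Thin this event with an independent coin, to obtain an indicator $\xi_z$ of mean exactly $p$ given $o$. (For smaller $n$, set $\xi_z=0$.) Let $X_z=\xi_z\one\{Y_z\le1\}$. If $X_z=1$, then $(z,r_j)$ is a $\delta$-shield for $\phi_n$.

Let $\psi_+(x)=(1-|x_1|)_+(1-|x_2|)_+$, let $\psi_-$ be Lipschitz with $\one_{B(32)}\le\psi_-\le\one_{B(33)}$, and set $\psi=\psi_+-10^{-4}\psi_-$. Then $\sum_{z\in\Z^2}\psi(\cdot-z)\ge1/2$. Define
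\[
f_j=\sum_{z\text{ of level }j}X_z\psi_z,\qquad\psi_z(x)=\psi((x-z)/r_j),\qquad\Pi_k=\prod_{j=1}^k(1+\theta f_j).
\]
We have $|f_j|\le1$, and both $f_j$ and $\log\Pi_j$ are Lipschitz with constant $C/r_j$, where $C$ is absolute. By Skorokhod's theorem, we can pass to a subsequence and couple the networks so that almost surely every $f_j$ converges locally uniformly as $n\to\infty$. We keep the same notation for the limits. Their joint law is translation invariant, because for finite $n$ it is invariant under lattice translations. In terms of the limits, define
\begin{equation}\label{S}
\cS=\{x\in\R^2:\ \Pi_k(x)\le k^2\text{ for all large }k\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
First let $n$ be finite, $\omega=\omega_n^{v,D}$, and $I_k=\int|x-v|\,\Pi_k(x)\,\omega(dx)$. Then
\[
I_k-I_{k-1}=\theta\sum_{z\text{ of level }k}X_z\int|x-v|\,\Pi_{k-1}\,\psi_z\,d\omega.
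\]
If $|z-v|>200r_k$, then the weight $|x-v|\Pi_{k-1}$ varies by a factor at most $4$ on $B(z,33r_k)$. Since $64\delta\le10^{-4}$, Proposition \ref{shield} shows that the corresponding term is at most $0$. The boundedly many other terms contribute at most $Cr_k2^k$, which is summable. Hence $I_k\le I_0+C$ for all $k$.

This bound passes to the limits in the theorem. For the limit, then, $\sum_kk^{-2}\Pi_k(x)<\infty$ for $\omega$-almost every $x\ne v$. All such $x$ belong to $\cS$.
\end{proof}

\subsection{Averages along segments}
Say that level $j$ is \emph{bad at $x$} if $f_j$ has average less than $p/8$ on some segment of length $\ell_j$ which meets $B(x,\ell_j)$.

\begin{lem}\label{lines}
If $K$ and then $N$ are large enough, the following holds for all $k,R\ge1$. With probability at least $1-CR^2e^{-k}$, at every $x\in B(R)$ fewer than $\theta k/3$ of the levels $1,\dots,k$ are bad.
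\end{lem}

\begin{proof}
Fix $x$, a finite set $J$ of levels, and for each $j\in J$ a segment $S_j\subset B(x,4\ell_j)$ of length $\ell_j$. We claim that
\begin{equation}\label{fixed}
\PP\big(f_j\text{ has average less than }p/4\text{ on }S_j\text{ for all }j\in J\big)\le2^{|J|}e^{-cN|J|},
\end{equation}
where $c$ does not depend on $N$. The condition is open, so it suffices to prove this for large finite $n$, given $o$.

The average on $S_j$ equals $\sum_za_zX_z$, where $a_z$ is the average of $\psi_z$. We have $|a_z|\le C/N$ and $\sum_za_z\ge1/2$. Only the at most $CN$ sites within distance $50r_j$ of $S_j$ contribute. Discard those within distance $100Kr_j$ of $x$. Their total weight $\sum|a_z|$ is at most $CK/N\le p/100$. For the remaining sites, the sets $T$ belonging to different levels are disjoint.

If the average on $S_j$ is less than $p/4$, then the remaining sites of level $j$ satisfy one of
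\[
\text{(1)}\quad\sum_za_z\xi_z<0.4p,\qquad\qquad\text{(2)}\quad\sum_z|a_z|\one\{Y_z>1\}\ge p/10.
\]
The sum in (1) has mean at least $0.49p$, and it splits into $CK^2$ sums of independent terms. By Hoeffding's inequality, (1) has probability at most $e^{-cN}$. These events are independent for different $j$.

If (2) holds for all $j$ in a set $J'$, then the remainders of the at most $CN|J'|$ sites involved sum to at least $cpN|J'|$, with $c$ and $C$ absolute. These sites satisfy the hypothesis of Lemma \ref{dec}(b) with an absolute $A$. Indeed, the sites of one level lie along a segment, and the radii of all sites of levels greater than $j$ sum to at most $Cr_j/N$. So for large $K$ this has probability at most $e^{-cN|J'|}$. One of (1) and (2) holds for at least half of the levels in $J$, which proves \eqref{fixed}.

Now move $x$ to the nearest point of $\ell_k\Z^2$. For each $j$, there is a net of at most $N^C$ segments in $B(x,4\ell_j)$ which approximates every relevant segment within $r_j/N$. This approximation changes the average of $f_j$ by at most $C/N\le p/8$. Take a union bound over $x$, over $J$ with $|J|\ge\theta k/3$, and over the segments. The failure probability is at most $CR^2N^{Ck}e^{-cN\theta k/3}$, which is small enough if $N$ is large.
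\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm2}(ii) and (iii)]
Almost surely, for every $R$ the event of Lemma \ref{lines} holds for all large $k$. Assume this, and let $\Gamma$ be a $C^1$ curve parametrized by arc length. Call the intervals $[i\ell_j,(i+1)\ell_j)$ \emph{cells} of level $j$. Call such a cell bad if $f_j\circ\Gamma$ has average less than $p/16$ on it.

On a cell of level $j$, the curve is within $o(\ell_j)$ of a segment traversed at unit speed, and $f_j$ is Lipschitz with constant $CN/\ell_j$. So for $j$ larger than some $j_0=j_0(\Gamma)$, level $j$ is bad at every point of the image of a bad cell. It suffices to treat one cell $J_0$ of level $j_0$, with $j_0$ arbitrarily large. Let $b_k(s)$ be the number of bad cells of levels $j_0+1,\dots,k$ which contain $s$, and set
\[
Z_k=\int_{J_0}\Pi_k(\Gamma(s))^{-1}e^{-3\theta b_k(s)}\,ds.
\]
On a cell of level $k$, the function $\Pi_{k-1}\circ\Gamma$ varies by a factor at most $e^{C/N}\le e^{\theta^2}$. If the cell is not bad, the average of $(1+\theta f_k\circ\Gamma)^{-1}$ on it is at most $1-\theta p/16+2\theta^2\le e^{-4\theta^2}$. If it is bad, then $(1+\theta f_k)^{-1}e^{-3\theta}\le e^{-\theta}\le e^{-4\theta^2}$. Hence $Z_k\le e^{-3\theta^2}Z_{k-1}$. For large $k$ we have $b_k\le\theta k/3$, and so
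\begin{equation}\label{curve}
\int_{J_0}\Pi_k(\Gamma(s))^{-1}ds\le C_\Gamma\,e^{-2\theta^2k}.
\end{equation}
Define $c$ by $\ell_k^c=e^{-\theta^2k}$. Since $\Pi_k$ varies by a factor at most $2$ over distance $\ell_k$, at most $C_\Gamma\ell_k^{c-1}$ cells of level $k$ have an image which meets $\{\Pi_k\le k^2\}$. By \eqref{S}, $\dim(\cS\cap\Gamma)\le1-c$. A rectifiable curve is covered, up to a set of zero length, by countably many regular $C^1$ curves. This proves (ii).

For a fixed unit segment we may take $j_0=0$, and then \eqref{curve} holds with $C_\Gamma=1$ on the event of Lemma \ref{lines}. By translation invariance and Markov's inequality, $\PP(\Pi_k(x)\le2k^2)\le C\ell_k^c$ for every $x$. Let $\cS_i=\bigcap_{k\ge i}\{\Pi_k\le k^2\}$. It follows that $\cS_i$ meets a given set of diameter $d$ with probability at most $C_id^c$. If $s>\max\{\dim E,c\}$, then $E$ has covers with $\sum d^s$ arbitrarily small. The sum of $d^{s-c}$ over the members which meet $\cS_i$ has expectation at most $C_i\sum d^s$. By Fatou's lemma, $\dim(\cS_i\cap E)\le s-c$ almost surely. This proves (iii).
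\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Include the measures $\omega_n^{0,D_n}$ in the Skorokhod coupling above. Their limit is supported on $\partial D$, which does not contain $0$. Apply parts (i) and (iii) of Theorem \ref{thm2}, with $E=\partial D$.
\end{proof}

\section{Boundary estimates for regular networks}\label{sec5}
We now turn to Theorem \ref{thm3}. This section is deterministic. Fix $\Lambda$ and an integer $m$ which is large depending on $\Lambda$. Suppose that $2^{-m}/a$ is an integer and is at least $100$. A network is \emph{$\Lambda$-regular} if
\[
\sC(z,r)\le\Lambda\ \text{ and }\ \sR(z,r)\le\Lambda\quad\text{for all }z\in B(2^{m+1})\text{ and dyadic }r\in[2^{-m},2^m].
\]
We assume this throughout the section. The constants, including a small exponent $\beta\in(0,1)$, depend only on $\Lambda$.

In this range of scales, Lemma \ref{basic}(d) is a Harnack inequality. Lemma \ref{basic}(b) and \eqref{hole} give
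\begin{equation}\label{holder}
\osc_{B(z,r)}u\le C(r/\rho)^\beta\osc_{B(z,\rho)}u\qquad\text{for $u$ tame in $B(z,\rho)$,}\quad2^{-m}\le r\le\rho\le2^m.
\end{equation}
Only the annuli centered at $z$ are used here. We also have the following \emph{hitting estimate}. Take a fixed rectilinear polygon with a marked side and a marked interior point, and dilate it by a factor $r\ge1$, staying inside $B(2^m)$. Then the walk from the marked point exits through the marked side with probability at least $c$, where $c$ depends also on the marked polygon. Indeed, by \eqref{holder} this probability is at least $1/2$ within distance $cr$ of the middle of the side, and we can apply Harnack's inequality along a chain of boxes.

\subsection{A boundary Harnack principle}
Let $H_r=(-r,r)\times(0,r)$, $H=H_{2^m}$ and $z_r=(0,r)$. Let $\cP_r$ be the set of functions $V\ge0$ on $\overline{H_r}$ which are positive and harmonic in $H_r$ and vanish on the bottom side. Let $I=[-1,1]$ and $h=\one_{[0,1]}-\one_{[-1,0]}$, regarded as a subset of the horizontal axis and a function on it. Indicators of intervals take the value $1/2$ at the endpoints. Define the flux and the \emph{imbalance} of $V$ by
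\[
\Phi_V(f)=\sum_{y\in a\Z\times\{0\}}f(y)\,\sigma_{y,y+(0,a)}\,V(y+(0,a)),\qquad\Delta(V)=\frac{\Phi_V(h)}{\Phi_V(\one_I)}\in[-1,1].
\]

\begin{lem}\label{bhp}
Let $V,V'\in\cP_r$, where $r\in[2^8,2^m]$ is dyadic.
\begin{enumerate}
\item[(a)] $V\le CV(z_{r/2})$ on $H_{r/2}$, and $V/V'\asymp V(z_{r/2})/V'(z_{r/2})$ on $H_{r/128}$.
\item[(b)] $\Phi_V(\one_I)\asymp V(z_1)$, and $|\Delta(V)-\Delta(V')|\le Cr^{-\beta}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first claim that if $u\ge0$ is harmonic in $H_{4s}\setminus H_{s/2}$ and vanishes on the axis, then
\begin{equation}\label{carleson}
u\le Cu(z_s)\quad\text{on }A(0,s).
\end{equation}
Let $y\in A(0,s)$ with $u(y)>0$. By the maximum principle, there is a path on which $u\ge u(y)$ and which crosses the upper half of $A(0,2s)$ or of $A(0,s/2)$. Start a walk at the center of the top part of that half-annulus. It exits the half-annulus through each of the two sides on the axis with probability at least $c$. By planarity, for one of these two sides, every trajectory exiting there meets the path. So $u\ge cu(y)$ at the starting point, and Harnack's inequality gives \eqref{carleson}. Taking $s=r/4$ and using the maximum principle, we get the first claim of (a).

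Now let $s=r/16$, and let $G$ be the Green function of $H_r$. We claim that
\begin{equation}\label{factor}
V(x)\asymp V(z_s)\,G_{z_s}(x)\qquad\text{for }x\in H_{s/8}.
\end{equation}
By Lemma \ref{basic}(e), $G_{z_s}(z_{4s})\le\Lambda$. By Harnack's inequality, $G_{z_s}\le C$ and $V\ge cV(z_s)$ on $\partial B(z_s,s/4)$. The maximum principle then gives the lower bound in \eqref{factor}. For the upper bound, let $\eta$ be the minimizer for $\sC(0,s)$. Then
\[
V(x)=\cE(G_x,\eta V)-\cE(\eta G_x,V)=\sum_e\sigma_e\nabla\eta\,\big(\bar V\,\nabla G_x-\bar G_x\nabla V\big).
\]
By \eqref{carleson}, $V\le CV(z_s)$ and $G_x\le CG_x(z_s)$ on $A(0,s)$. Cover the support of $\nabla\eta$ by boundedly many small boxes and apply Lemma \ref{basic}(b). The energies of $V$ and $G_x$ on this support are then at most $CV(z_s)^2$ and $CG_x(z_s)^2$. Cauchy--Schwarz gives \eqref{factor}, and hence the second claim of (a).

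Take $r=2^8$ in \eqref{factor}. The flux of $G_{z_{16}}$ through $I$ is an exit probability, which is of order $1$ by the hitting estimate. This gives the first claim of (b). Next, let $t_-$ and $t_+$ be the extreme values of $V/V'$ on $H_\rho$. Apply (a) at scale $\rho/2$ to compare $V-t_-V'$ and $t_+V'-V$ with $V'$. It shows that the oscillation of $V/V'$ on $H_{\rho/256}$ is at most $(1-c)(t_+-t_-)$. Iterating from $\rho=r/128$, we find that $V/V'$ is constant on $H_2$ up to a factor $1+Cr^{-\beta}$. This gives the second claim of (b).
\end{proof}

\subsection{Dependence of the imbalance on the network}
Let $U\in\cP_{2^m}$ be the function equal to $1$ on the three other sides of $H$. Write $\Phi=\Phi_U(\one_I)$, and call $\Delta=\Delta(U)$ the \emph{imbalance of the network}. For $f$ supported on $I$, let $u_f$ be its harmonic extension to $H$, with zero values on the rest of $\partial H$. Then $\Phi_U(f)=-\cE(u_f,U)$, where only the edges meeting $H$ are counted. Both functions are harmonic with fixed boundary values, so $\partial\Phi_U(f)/\partial\log\sigma_e=-\sigma_e\nabla u_f\nabla U$. Consequently
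\begin{equation}\label{kappa}
\kappa:=\sum_e\frac{\partial\Delta}{\partial\log\sigma_e}\,\delta_{m_e}=-\frac{\mu_{w,U}}{\Phi},\qquad\text{where }w=u_{h-\Delta\one_I}.
\end{equation}
The total mass of $\kappa$ is zero, since $\Delta$ is unchanged when all conductances are multiplied by a constant.

\begin{lem}\label{decay}
We have $|w|\le2$, and $U\le C\Phi$ on $H\cap B(8)$. For dyadic $r\in[1,2^m]$,
\[
\sup_{H\setminus B(r)}|w|\ \cdot\sup_{H\cap B(8r)}U\le Cr^{-\beta}\Phi.
\]
\end{lem}

\begin{proof}
We have $U\le CU(z_{r/2})$ on $H\cap B(8r)$. This follows from Lemma \ref{bhp}(a) and Harnack's inequality if $16r\le2^m$, and from the hitting estimate otherwise. Together with Lemma \ref{bhp}(b), this proves all claims for $r<2^8$. Let $r\ge2^8$ and $y\in H\setminus B(r)$. The Green function $G_y$ of $H$ belongs to $\cP_r$, and
\[
w(y)=\Phi_{G_y}(h-\Delta\one_I)=\Phi_{G_y}(\one_I)\,\big(\Delta(G_y)-\Delta\big).
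\]
By Lemma \ref{bhp}, the second factor is $O(r^{-\beta})$ and the first is at most $C\Phi\,G_y(z_{r/2})/U(z_{r/2})$. Finally, $G_y(z_{r/2})\le\Lambda$ by Lemma \ref{basic}(e).
\end{proof}

\begin{lem}\label{stable}
Let $x\in I$ and $s=2^{-m}$. Let $\sigma'$ be any network which agrees with $\sigma$ on $B(x,2^{m+1})\setminus B(x,s)$. If $V'$ belongs to $\cP_{2^m}$ for $\sigma'$, then its imbalance for $\sigma'$ is within $Cms^\beta$ of $\Delta$. Also, the flux of $U$ through $B(x,s)$ is at most $Cs^\beta\Phi$.
\end{lem}

\begin{proof}
Let $V$ be $\sigma$-harmonic in $H$ with the boundary values of $V'$. The estimate \eqref{holder} at $x$ holds for both networks. So on $B(x,8s)$ both functions are at most $\tau=Cs^\beta\max_{B(x,1)}(V+V')$. The difference $V-V'$ is harmonic in $H\setminus B(x,2s)$ and vanishes on $\partial H$. Hence $|V-V'|\le\tau u$, where $u$ is the probability of hitting $B(x,2s)$ before $\partial H$. Since $s$ is small, it follows that
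\[
\tau\le Cs^\beta\max_{B(x,1)}V\le Cs^\beta\Phi_V(\one_I).
\]
By Lemma \ref{basic}(c), the fluxes of $V$ and $V'$ through $B(x,4s)$ are at most $C\tau$. This includes the last claim of the lemma. The rest of $I$ is covered by $Cm$ boxes of dyadic radii at least $s$ whose doubles avoid $B(x,2s)$. The flux of $u$ through each of them is at most $C$, again by Lemma \ref{basic}(c). So the two flux measures on $I$ differ by at most $Cm\tau$ in total variation. Finally, $|\Delta(V)-\Delta|\le Cs^\beta$ by Lemma \ref{bhp}(b).
\end{proof}

\section{Fluctuations of the imbalance at high temperature}\label{sec6}
From now on $\gamma$ is small. A network is \emph{admissible} if it has field $\phi_{-l,n}$ and mesh $a=2^{-n}\zeta^{-1}$, where $0\le l\le\gamma^{-1/2}$, $n\ge7$, and $\zeta\ge\sqrt{n+l}$ is an integer. All estimates are uniform over admissible networks. Statements about $L^p$ norms hold for $\gamma$ small depending on $p$. An event is \emph{negligible} if its probability is $O(\gamma^q)$ as $\gamma\to0$, for every $q$.

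\subsection{Decay of energy and concentration}
We use the following input from \cite[Propositions 3.8 and 6.14]{DW}. For $\gamma<\gamma_0$ and the field $\phi_n$, the effective resistance $R$ between opposite sides of a fixed rectangle satisfies
\[
\PP(R>T)\le C\exp\big(-c(\log T)^2/\log\log T\big),\qquad T>3,
\]
with constants depending only on the rectangle. Let
\[
\Xi(z,r)=\sup_{y\in B(z,r)}\max\{\sC(y,r),\sR(y,r)\}.
\]
By \eqref{glue} and duality, $\Xi(z,1)$ has bounded moments of all orders for the field $\phi_n$. For an admissible network and $100a\le2^{-k}\le1$, split the field at scale $2^{-(k\wedge n)}$. On $B(z,3\cdot2^{-k})$, the coarse part is a Gaussian variable of variance at most $k+l$, plus an oscillation with Gaussian tails. The fine part vanishes if $k\ge n$, and is otherwise handled by scaling. Hence
\begin{equation}\label{mom}
\|\Xi(z,2^{-k})\|_p\le C_pe^{C_p\gamma^2k}.
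\end{equation}
The same splitting shows that the products $\sC(z,r)\sR(z,2r)$ are tight, uniformly in the dyadic radius $r$.

\begin{lem}\label{frost}
For every $p\ge1$ there exist $\alpha>0$ and a random variable $M\ge1$ with $\|M\|_p\le C_p$ such that the following hold, for the admissible network and for all networks whose conductances are within a factor $2$ of it. Let $y\in B(8)$, let $100a\le r\le\rho/16\le1/16$ be dyadic, and let $u$ be tame in $B(y,\rho)$ with $|u|\le1$.
\begin{enumerate}
\item[(a)] $\Xi(y,r)\le Mr^{-\alpha}$ and $\mu_u(B(y,r))\le C_\rho Mr^{4\alpha}$.
\item[(b)] If $|w|\le1$ and $w$ is tame in every sub-box of $B(y,\rho)$ at distance at least $2a$ from a given point $y_0$, then $|\mu_{u,w}|(B(y,r))\le C_{p,\rho}Mr^\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (a) for $y\in B(9)$. Call $i\ge1$ good for $y$ if $\sC(y,16^{-i})\sR(y,2\cdot16^{-i})\le\Lambda_1$. The blocks $B(y,4\cdot16^{-i})\setminus B(y,16^{-i})$, with $K=2$, have disjoint sets $T$. So the corresponding products for the local fields are independent and tight. Combine this with Lemma \ref{dec}(a) and a union bound over subsets of scales. For any $A$, we can then choose $\Lambda_1$ so that, with probability at least $1-e^{-Ak}$, at least half of $1,\dots,k$ are good. Let $k_0$ be the largest $k$ with $16^{-k}\ge100a$ for which this fails at some $y\in16^{-k}\Z^2\cap B(10)$, or $k_0=0$ if there is none. If $A$ is large, $16^{k_0}$ is bounded in $L^{2p}$. Apply \eqref{hole} at the good scales, with $4\Lambda_1$ in place of $\Lambda$, around a grid point near $y$. For some $\alpha=\alpha(\Lambda_1)\in(0,1/4)$, we get
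\[
\mu_u(B(y,r))\le C_\rho16^{k_0}r^{4\alpha}\mu_u(B(y,\rho/2)).
\]
Next, apply \eqref{mom} with a high moment and sum over dyadic boxes. For small $\gamma$, the supremum of $r^\alpha\Xi(y,r)$ over $y\in B(9)$ and dyadic $r\in[100a,1]$ is bounded in $L^{2p}$. In the same way, so is the maximum of $a^\alpha\sigma_e$ over the edges in $B(10)$. Lemma \ref{basic}(b) bounds $\mu_u(B(y,\rho/2))$, and (a) follows.

For (b), group the edges of $B(y,r)$ according to the dyadic size $d$ of their distance from $y_0$, truncated to $[1000a,\rho]$. Each group is covered by boundedly many boxes of size comparable to $d$. By Lemma \ref{basic}(b), or by the bound on $\sigma_e$ when $d\le Ca$, the energy of $w$ on the group is at most $CMd^{-\alpha}$. By (a), the energy of $u$ on it is at most $C_\rho M(r\wedge d)^{4\alpha}$. Apply Cauchy--Schwarz and sum over $d$.
\end{proof}

Let $F$ be a locally Lipschitz function of finitely many conductances, and let $\kappa_F=\sum_e(\partial F/\partial\log\sigma_e)\delta_{m_e}$. The gradient of $F$ with respect to the white noise is $\nabla_WF=-\gamma\cK\kappa_F$, where
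\[
\cK\kappa(y,t)=\one\{4^{-n}<t<4^l\}\int k_t(x-y)\,\kappa(dx).
\]
The Gaussian Poincar\'e inequality in $L^p$ \cite{Pis} gives
\begin{equation}\label{poinc}
\|F-\EE F\|_p\le C_p\gamma\,\big\|\,\|\cK\kappa_F\|_{L^2(dy\,dt)}\big\|_p.
\end{equation}
Note that $\int k_t(x-y)k_t(x'-y)\,dy=(2t)^{-1}e^{-|x-x'|^2/2t}$. So if $|\kappa|(\R^2)\le M$ and $|\kappa|(B(y,r))\le Mr^\alpha$ for all $y$ and $a\le r\le1$, then
\begin{equation}\label{small}
\int|\cK\kappa(y,t)|^2dy\le CM^2t^{-1}\min\{t^{\alpha/2},1\}.
\end{equation}
In particular, if $\kappa_F$ satisfies these bounds with $\|M\|_p\le C_p$, then
\begin{equation}\label{conc}
\|F-\EE F\|_p\le C_p\gamma\sqrt{1+l}\le C_p\gamma^{3/4}.
\end{equation}

This applies to $F=\Xi(z,1)$. Indeed, $F$ is a maximum of finitely many smooth functions, so almost surely $\pm\kappa_F$ is the energy measure of a primal or dual minimizer. Such a minimizer is tame in all boxes of radius $1/8$, and Lemma \ref{frost} applies to both networks. By \eqref{mom} and \eqref{conc}, there is an absolute constant $\Lambda_0$ such that $\{\Xi(z,1)>\Lambda_0\}$ is negligible.

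Let $\beta$ be the exponent of Section \ref{sec5} for $\Lambda=2\Lambda_0$, and fix
\[
m=\lceil3\beta^{-1}\log_2(1/\gamma)\rceil.
\]
A \emph{reference network} is an admissible network with $l=2m+1$ and $n\ge m+7$. Its dilations by $2^i$, $|i|\le m$, are admissible. Let $\Xi^*$ be the least $\Lambda$ for which it is $\Lambda$-regular. A union bound over $2^{Cm}\le\gamma^{-C}$ boxes shows that $\{\Xi^*>\Lambda_0\}$ is negligible.

\subsection{The limit $\gamma\to0$}
\begin{lem}\label{homog}
Every sequence of reference networks with $\gamma\to0$ has a subsequence which can be coupled so that, almost surely, the networks are eventually $\Lambda_0$-regular and the following hold.
\begin{enumerate}
\item[(a)] If functions $u_i$ are harmonic for the $i$-th network in an open set and converge locally uniformly there along a subsequence, then the limit is a classical harmonic function.
\item[(b)] Every subsequence has a further subsequence and a number $\bar\sigma\ge0$ with the following property. Whenever $u_i\to u$ and $w_i\to w$ are as in (a), we have $\mu_{u_i,w_i}\to\bar\sigma\,\nabla u\cdot\nabla w\,dx$ vaguely in the open set.
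\end{enumerate}
The coupling can be chosen so that any given tight sequence of random vectors also converges almost surely.
\end{lem}

\begin{proof}
(a) Fix a point $z$ with dyadic rational coordinates, and dyadic radii $\rho\le r/4\le1/4$. Let $u_0$ equal $1$ on $B(z,\rho)$, equal $0$ on and outside $\partial B(z,r)$, and be harmonic in between. Let $\nu$ be the restriction of $Lu_0$ to $\partial B(z,r)$. Its total mass is $\cE(u_0)\le\sC(z,\rho)$. In a regular network this mass is at least $c(\rho,r)$, by the second bound of Lemma \ref{basic}(b) along a chain of boxes.

For an arc $J\subset\partial B(z,r)$ with dyadic endpoints, we have $\kappa_{\nu(J)}=-\mu_{u_0,u_J}$, as in \eqref{kappa}. Here $u_J$ is the harmonic extension of $\one_J$ to the region between the two boxes. By Lemma \ref{frost}(b) and \eqref{conc}, the variance of $\nu(J)$ tends to $0$. So along a subsequence, $\nu/|\nu|$ converges in probability to a deterministic measure, for all $z,\rho,r$ at once. Because it is deterministic, this measure is the translate by $z$ of a measure $\nu_{\rho,r}$ on $\partial B(r)$ which has the symmetries of the square. By Skorokhod's theorem, we may assume that all these convergences are almost sure, and likewise for the regularity and the given random vectors.

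If $u_i$ is harmonic near $B(z,r)$, then $\sum u_iLu_0=0$. Hence $\int u_i\,d\nu/|\nu|$ is an average of $u_i$ over $B(z,\rho)$. Let $i\to\infty$, and then let $\rho\to0$ along a sequence for which $\nu_{\rho,r}$ converges to some $\nu_r$. The limit $u$, which is continuous by \eqref{holder}, satisfies $u(z)=\int u(z+y)\,\nu_r(dy)$. This extends to all $z$ by continuity, and then to mollifications of $u$. The measure $\nu_r$ has mean zero, and its covariance is a multiple of the identity of order $r^2$. A Taylor expansion as $r\to0$ shows that $u$ is harmonic.

(b) Fix a large box $Q$. Every harmonic polynomial is a uniform limit on $Q$ of functions harmonic for the networks. To see this, solve the Dirichlet problem with its boundary values. The solutions are asymptotically equicontinuous by \eqref{holder}. (At a boundary point, apply \eqref{holder} to the probability of exiting far from that point.) Part (a) identifies the limit. Let $g_i=(g_i^1,g_i^2)$ approximate the two coordinates in this way.

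By Lemma \ref{basic}(b) on small boxes, if $u_i\to u$ as in (a), then every limit point of $\mu_{u_i}$ is at most $C|\nabla u|^2dx$. So along a subsequence, $\mu_{g_i^j,g_i^k}\to A_{jk}(x)\,dx$ in the interior of $Q$, for a bounded symmetric nonnegative matrix $A$. For each $q\in\R^2$, the limit points of $\mu_{u_i-q\cdot g_i}$ are at most $C|\nabla u-q|^2dx$. Apply this on small squares, with $q$ the gradient at the center, and use Cauchy--Schwarz. We obtain $\mu_{u_i,w_i}\to A\nabla u\cdot\nabla w\,dx$.

Now let $u$ be a harmonic polynomial, and let $F$ be smooth with compact support in the interior of $Q$. Then
\[
0=\cE(F(g_i),u_i)=\sum_{j=1,2}\int(\partial_jF+o(1))\,d\mu_{g_i^j,u_i}\longrightarrow\int A\nabla F\cdot\nabla u\,dx.
\]
Taking $u=x_1$ and $u=x_2$ gives $\operatorname{div}A=0$. Taking $u=x_1x_2$ and $u=x_1^2-x_2^2$ then gives $A_{12}=0$ and $A_{11}=A_{22}$. So $A$ is a constant multiple of the identity. A diagonal argument over $Q$ finishes the proof.
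\end{proof}

\subsection{Variance of the imbalance}
\begin{prop}\label{var}
The imbalance $\Delta$ of a reference network $\sigma$ satisfies the following as $\gamma\to0$, uniformly in $n$ and $\zeta$.
\begin{enumerate}
\item[(a)] $\|\Delta\|_p\le C_p\gamma$ for every $p$.
\item[(b)] $\EE\Delta^2=\frac12\gamma^2\log2+o(\gamma^2)$.
\item[(c)] Outside a negligible event, the following holds. Let $x\in I$, and let $\sigma'$ be any network such that $\log(\sigma'/\sigma)$ has oscillation at most $2\gamma^2$ on $B(x,2^{m+1})\setminus B(x,2^{-m})$. Then every function in $\cP_{2^m}$ for $\sigma'$ has imbalance within $\gamma^{3/2}$ of $\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: bounds on $\kappa$.} Fix $p\ge4$; constants in this proof may depend on $p$. For $0\le i<m$, let $M_i$ be the variable of Lemma \ref{frost} for the network dilated by $2^{-i}$. Then $\sM=\sum_i2^{-\beta i/2}M_i$ is bounded in $L^p$. Suppose that the network is $2\Lambda_0$-regular.

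Split $H$ into its intersections with $B(2)$, for $i=0$, and with $A(0,2^i)$, for $1\le i<m$. On the $i$-th piece, apply Lemma \ref{frost}(b) to $w$ and $U$ in boxes of radius $2^{i-2}$. This is allowed: the boundary values of $w$ jump only at $0$ and $\pm1$, where $U$ is tame, and those of $U$ jump only at the bottom corners of $H$, where $w$ is tame. By Lemma \ref{decay}, the product of the suprema of $|w|$ and $U$ on such a box is at most $C2^{-\beta i}\Phi$. So the measure $\kappa$ of \eqref{kappa} satisfies
\begin{equation}\label{kb}
\int(1+|x|)^{\beta/4}d|\kappa|\le C\sM,\qquad|\kappa|(B(y,r))\le C\sM r^\alpha\quad(y\in\R^2,\ a\le r\le1).
\end{equation}
Recall that $\kappa$ has total mass zero, and note that $\|k_t(x-\cdot)-k_t\|_2\le Ct^{-1/2}(|x|/\sqrt t)^{\beta/4}$. Together with \eqref{small}, this gives
\begin{equation}\label{dom}
\int|\cK\kappa(y,t)|^2dy\le C\sM^2t^{-1}\min\{t^{\alpha/2},t^{-\beta/4}\}.
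\end{equation}

\textbf{Step 2: proof of (a).} Let $\chi=\min\{1,(2-\Xi^*/\Lambda_0)_+\}$. Reflection in the vertical axis preserves $\chi$ and changes the sign of $\Delta$, so $\EE[\chi\Delta]=0$. The gradient of $\chi$ vanishes outside a negligible event. By Lemma \ref{frost} and \eqref{small}, applied in each of $\gamma^{-C}$ boxes, its norm is at most $\gamma^{-C}$ in $L^{2p}$. By H\"older's inequality,
\begin{equation}\label{grad}
\nabla_W(\chi\Delta)=-\gamma\chi\,\cK\kappa+O(\gamma^2)\quad\text{in }L^p(\PP;L^2(dy\,dt)).
\end{equation}
The network is $2\Lambda_0$-regular where $\chi>0$. So \eqref{poinc} and \eqref{dom} give $\|\chi\Delta\|_p\le C_p\gamma$. Since $|\Delta|\le1$ and $\{\chi<1\}$ is negligible, (a) follows.

\textbf{Step 3: proof of (c).} With probability at least $1-C\gamma^{p/4}$, we have $\Xi^*\le\Lambda_0$ and $\sM\le\gamma^{-1/4}$. Assume this. Multiply $\sigma'$ by a constant so that $|\log(\sigma'/\sigma)|\le\gamma^2$ on the given annulus. Let $\sigma''$ equal $\sigma'$ on this annulus and $\sigma$ elsewhere. The networks $\sigma^{1-s}(\sigma'')^s$, $0\le s\le1$, are $2\Lambda_0$-regular and within a factor $2$ of $\sigma$, so they all satisfy \eqref{kb}. Hence the imbalance of $\sigma''$ is within $C\gamma^{7/4}$ of $\Delta$. Lemma \ref{stable}, applied to $\sigma''$, adds an error of at most $Cm\gamma^3$. Since $p$ is arbitrary, (c) follows.

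\textbf{Step 4: the limit of $\kappa$.} To prove (b), take any sequence of reference networks with $\gamma\to0$. It suffices to prove (b) along a subsequence. Use the coupling of Lemma \ref{homog}, chosen so that $\sM$ converges and $\Delta\to0$ almost surely. Let $w_0$ be the Poisson integral of $h$ in the upper half-plane. We claim that, almost surely,
\begin{equation}\label{klim}
\kappa\longrightarrow\kappa_0=-\tfrac12\,\partial_2w_0\,\one\{x_2>0\}\,dx\quad\text{against bounded continuous functions.}
\end{equation}
In proving this we may pass to further subsequences.

By Lemma \ref{bhp}(a), Harnack's inequality and \eqref{holder}, the functions $U/U(z_1)$ are locally bounded and asymptotically equicontinuous on the closed half-plane. Any limit is a nonnegative harmonic function which vanishes on the axis and equals $1$ at $z_1$. So it is $x_2$. In the same way, $w\to w_0$ locally uniformly away from $0$ and $\pm1$, since a bounded harmonic function is determined by its boundary values off a finite set. By Lemma \ref{homog}(b) and $\Phi\asymp U(z_1)$, we may assume that $\kappa\to-b\,\partial_2w_0\,dx$ vaguely in the open half-plane, for some $b\ge0$.

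The measures $|\kappa|$ are asymptotically tight in the open half-plane. Near infinity and near the three jump points, this follows from \eqref{kb}. On a compact part of the axis away from these points, consider the strip of height $\epsilon$. By Lemma \ref{basic}(b), the energy of $w$ on it is bounded. By the same lemma on $O(1/\epsilon)$ boxes of size $\epsilon$, the energy of $U/U(z_1)$ on it is eventually $O(\epsilon)$. So its $|\kappa|$-measure is eventually $O(\sqrt\epsilon)$.

It remains to find $b$. Summation by parts gives
\[
\int\bar w\,d\kappa=-\frac{\cE(w^2,U)}{2\Phi}=\frac{\Phi_U((h-\Delta\one_I)^2)}{2\Phi}\longrightarrow\frac12.
\]
Here we used $\Delta\to0$, and the last claim of Lemma \ref{stable} at the three jump points. By tightness, the left-hand side tends to $-b\int w_0\,\partial_2w_0\,dx=\frac b2\int h^2=b$. Hence $b=1/2$, which proves \eqref{klim}.

\textbf{Step 5: proof of (b).} Let $\cK_0$ be defined like $\cK$, but with all $t>0$ allowed. By \eqref{klim}, \eqref{dom} and the $L^4$ bound on $\sM$, we have $\chi\cK\kappa\to\cK_0\kappa_0$ in $L^2(\PP;L^2(dy\,dt))$. Any function $F$ of the noise with square integrable gradient satisfies $\|\EE\nabla_WF\|_2^2\le\operatorname{Var}F\le\EE\|\nabla_WF\|_2^2$. Since $\cK_0\kappa_0$ is deterministic, \eqref{grad} gives $\gamma^{-2}\EE\Delta^2\to\|\cK_0\kappa_0\|_2^2$.

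We compute this norm by Fourier transform. We have
\[
\int_0^\infty|\hat k_t(\xi)|^2dt=\frac{2\pi}{|\xi|^2},\qquad\hat\kappa_0(\xi)=\frac{|\xi_1|\,\hat h(\xi_1)}{2(|\xi_1|+i\xi_2)},\qquad|\hat h(\xi_1)|^2=\frac{16\sin^4(\xi_1/2)}{\xi_1^2}.
\]
Since $\int_\R|\xi|^{-4}d\xi_2=\pi/(2|\xi_1|^3)$, it follows that
\[
\|\cK_0\kappa_0\|_2^2=\frac1{8\pi}\int_{\R^2}\frac{\xi_1^2|\hat h(\xi_1)|^2}{|\xi|^4}\,d\xi=\frac1{16}\int_\R\frac{|\hat h(\xi_1)|^2}{|\xi_1|}\,d\xi_1=\frac12\int_0^\infty\frac{\sin^4u}{u^3}\,du=\frac{\log2}2.\qedhere
\]
\end{proof}

\section{The dimension at high temperature}\label{sec7}
We return to the field $\phi_n$. Let $\omega_n$ be the exit measure of $(-1,1)^2$ from the origin, with the mass of each boundary vertex spread uniformly over the boundary segment of one mesh size centered at it. This spreading does not change the limits.

Call a dyadic subinterval $J$ of a side \emph{interior} if it has length $2^{1-j_0}$ with $j_0\ge2m+1$, and its distance from the corners is at least $2^{m-j_0}$. For such $J$ and $x\in J$, let $I_j(x)$ be the dyadic interval of length $2^{1-j}$ containing $x$. Let $I_j^\pm(x)$ be its two halves, and set
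\[
\Delta_j(x)=\frac{\omega_n(I_j^+(x))-\omega_n(I_j^-(x))}{\omega_n(I_j(x))}.
\]
Below, sums and products over $j$ range over $j_0\le j<j_0+k$. We assume $n\ge j_0+k+m+7$. The terms $o(\gamma^2)$ are uniform in $J,x,k,n$.

\subsection{Combining the scales}
\begin{lem}\label{expmom}
Let $F$ be a bounded measurable function on $[-1,1]$ with $F(t)=\lambda t^2+O(|t|^3)$, where $\lambda\in\R$. Then
\[
\EE\exp\Big(\sum_jF(\Delta_j(x))\Big)\le\exp\Big(k\big(\tfrac12\lambda\gamma^2\log2+o(\gamma^2)\big)\Big).
\]
\end{lem}

\begin{proof}
Consider the blocks $V_j=B(x,2^{m+1-j})\setminus B(x,2^{-m-j})$ with $K=2^m$. Let $Y_j$ be their remainders for $\phi_n$. The sets $T_j$ are disjoint within each residue class modulo $P=4m+1$.

Let $W_j$ be the white noise which equals $W$ on $T_j$ and is resampled elsewhere, independently for each $j$. Let $\phi^{(j)}$ be the field $\phi_{j-2m-1,n}$ built from $W_j$, and let $Y_j'$ be its remainder. The fields $\phi^{(j)}$ are independent within each residue class. Also, $\phi^{(j)}$ has the same local field as $\phi_n$, so $\osc_{V_j}(\phi_n-\phi^{(j)})\le Y_j+Y_j'$.

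Map $I_j(x)$ onto $I$ by a lattice symmetry and a dilation by $2^j$, so that the square lies above the axis. Then $\phi^{(j)}$ defines a reference network, whose imbalance we call $\tilde\Delta_j$. For the network of $\phi_n$, the Green function of the square with pole at the origin becomes an element of $\cP_{2^m}$ with imbalance $\Delta_j(x)$. Let $E_j$ be the union of $\{Y_j'>\gamma\}$ and the exceptional event of Proposition \ref{var}(c). It depends only on $W_j$, and it is negligible by Lemma \ref{dec}(a), since $K\ge\gamma^{-3}$. Outside $E_j\cup\{Y_j>\gamma\}$ we have $|\Delta_j(x)-\tilde\Delta_j|\le\gamma^{3/2}$. Therefore
\[
F(\Delta_j(x))\le Z_j+C\one\{Y_j>\gamma\},\qquad Z_j=\lambda\tilde\Delta_j^2+C\big(\gamma^{3/2}|\tilde\Delta_j|+|\tilde\Delta_j|^3+\gamma^3+\one_{E_j}\big).
\]
By Proposition \ref{var}, we have $|Z_j|\le C$, $\|Z_j\|_p\le C_p\gamma^2$ and $\EE Z_j=\frac12\lambda\gamma^2\log2+o(\gamma^2)$. Since $P=O(\log(1/\gamma))$, the event $\{|Z_j|>1/P\}$ is negligible and $e^{CP}\le\gamma^{-C}$. Hence
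\[
\EE e^{2PZ_j}\le1+2P\,\EE Z_j+CP^2\EE Z_j^2+e^{CP}\PP(|Z_j|>1/P)\le\exp\big(2P(\EE Z_j+o(\gamma^2))\big).
\]
By Lemma \ref{dec}(a), any $i$ given events $\{Y_j>\gamma\}$ from one residue class occur together with probability at most $e^{-i/\gamma}$. So, for a class with $k'$ members, expanding the product gives
\[
\EE\prod_j\exp\big(2CP\one\{Y_j>\gamma\}\big)\le\big(1+e^{2CP-1/\gamma}\big)^{k'}=e^{k'o(\gamma^2)}.
\]
Now apply H\"older's inequality with $2P$ factors, two for each residue class.
\end{proof}

\begin{prop}\label{moments}
Fix $q>0$, and let $\mathcal D_k(J)$ be the partition of an interior interval $J$ into $2^k$ equal intervals. There exists $\tau=\tau(q,\gamma)=(q-1)(1-q\gamma^2/4)+o(\gamma^2)$ such that
\[
\EE\sum_{J'\in\mathcal D_k(J)}\omega_n(J')^q\le2^{-k\tau}.
\]
\end{prop}

\begin{proof}
Write $\langle\cdot\rangle$ for the average over $x\in J$, and let $\varepsilon_j(x)=\pm1$ according as $x\in I_j^\pm(x)$. Then
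\[
\sum_{J'}\omega_n(J')^q=\omega_n(J)^q\,2^{k(1-q)}\Big\langle\prod_j(1+\varepsilon_j\Delta_j)^q\Big\rangle.
\]
Fix $s>1$ with conjugate exponent $s'$, and let $g(t)=\frac12((1+t)^{qs}+(1-t)^{qs})$. Averaging over the finest scale first, we see that $\langle\prod_j(1+\varepsilon_j\Delta_j)^{qs}/g(\Delta_j)\rangle=1$. So by H\"older's and Jensen's inequalities,
\[
\EE\Big\langle\prod_j(1+\varepsilon_j\Delta_j)^q\Big\rangle\le\Big\langle\EE\prod_jg(\Delta_j)^{s'/s}\Big\rangle^{1/s'}.
\]
Apply Lemma \ref{expmom} to $F=(s'/s)\log g$, for which $\lambda=s'q(qs-1)/2$. The right-hand side is at most $2^{k(q(qs-1)\gamma^2/4+o(\gamma^2))}$. Since $s>1$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\omega$ be a limiting exit measure. We first check that it does not charge a corner $z$. By Lemma \ref{basic}(e), the Green function $G_0$ of the square is at most $\sR(z,1/4)$ on $B(z,1/4)$. By Lemma \ref{frost}(a) and Lemma \ref{basic}(b), it is at most $C\sR(z,1/4)Mr^{3\alpha/2}$ on $B(z,2r)$. By Lemma \ref{basic}(c), the exit measure of $B(z,r)$ is then at most $C\sR(z,1/4)M^2r^{\alpha/2}$. The random factors are tight in $n$, so $\omega(\{z\})=0$ almost surely.

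The rest of the boundary is covered by countably many interior intervals $J$ whose two neighbors are also interior. In a Skorokhod coupling, $\omega(J')\le\liminf\omega_n(3J')$, where $3J'$ is the union of $J'$ and its two neighbors. By Fatou's lemma and Proposition \ref{moments},
\[
\EE\int_J\omega(J_k(x))^{q-1}\,\omega(dx)=\EE\sum_{J'\in\mathcal D_k(J)}\omega(J')^q\le C_q2^{-k\tau}\quad\text{for all }k,
\]
where $J_k(x)$ is the member of $\mathcal D_k(J)$ containing $x$. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for $\omega$-almost every $x\in J$,
\[
\omega(J_k(x))^{q-1}\le k^22^{-k\tau}\quad\text{for all large }k.
\]
We may assume $\epsilon<1$. Apply this with $q=1+\epsilon$ and with $q=1-\epsilon$, and note that $\tau/(q-1)=1-q\gamma^2/4+o(\gamma^2)$. For small $\gamma$, we obtain
\[
1-\Big(\frac14+\epsilon\Big)\gamma^2\le\liminf_{k\to\infty}\frac{\log\omega(J_k(x))}{\log2^{-k}}\le\limsup_{k\to\infty}\frac{\log\omega(J_k(x))}{\log2^{-k}}\le1-\Big(\frac14-\epsilon\Big)\gamma^2
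\]
for $\omega$-almost every $x$. Both claims of the theorem now follow from Billingsley's lemma.
\end{proof}

\end{document}
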